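\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathbb B}
\newcommand{\G}{\mathscr G}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\title{The exact minimax risk and the exact modulus of stability\\ in Calder\'on's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a conductivity $\gamma$ on the unit ball of $\R^d$, $d\ge3$, from its Dirichlet-to-Neumann map observed in Gaussian white noise of level $\eps$. When $\gamma-1$ ranges over a Sobolev ball of integer order $\alpha>d/2+4$ and radius $R$, we prove that the minimax $L^2$-risk is
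\[
(1+o(1))\,R\Big(\frac{\pi}{4\log(1/\eps)}\Big)^{\alpha}.
\]
We also find the exact risk in the supremum norm and at each point $x$. The latter shows that the data resolve frequencies up to $4\log(1/\eps)/(\pi(1-|x|^2))$ and no higher. The modulus of conditional stability of the deterministic problem is asymptotic to twice the same quantities. On arbitrary smooth domains we obtain the sharp logarithmic exponents, with explicit upper and lower constants. The risk bounds are attained by a penalised least squares estimator followed by a frequency cut-off. The proofs use a microlocal stability estimate based on angular Carleman weights, and a non-linear construction of real conductivities that are almost invisible from the boundary.
\end{abstract}

\section{Introduction}

In electrical impedance tomography one applies voltages to the surface of a body, measures the resulting currents, and tries to infer the conductivity inside. Let $\OO\subset\R^d$, $d\ge3$, be a bounded smooth domain and $\gamma$ a positive function on it. A voltage $g$ produces the solution $u$ of
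\begin{equation}\label{cond}
\begin{cases}\nabla\cdot(\gamma\nabla u)=0&\text{on }\OO,\\ u=g&\text{on }\partial\OO,\end{cases}
\end{equation}
and the measurements are described by the Dirichlet-to-Neumann map $\Lambda_\gamma g=\gamma\,\partial u/\partial n$. Calder\'on \cite{C80} asked whether $\Lambda_\gamma$ determines $\gamma$, and Sylvester and Uhlmann \cite{SU87} proved that it does for smooth $\gamma$. In the statistical version of the problem, formulated by Abraham and Nickl \cite{AN19}, one observes
\begin{equation}\label{data}
Y_{jk}=\langle(\Lambda_\gamma-\Lambda_1)\phi_j,\phi_k\rangle+\eps W_{jk},\qquad j,k\ge1,\qquad W_{jk}\sim^{i.i.d.}N(0,1),
\end{equation}
where the $\phi_j$ are the Laplace--Beltrami eigenfunctions of $\partial\OO$.

The error of recovery is known to decay like a negative power of $\log(1/\eps)$, but the known upper and lower bounds for this power do not agree. Alessandrini \cite{A88} proved logarithmic stability with an exponent below one. Novikov \cite{N11} reached the exponent $m-3$ for Schr\"odinger potentials in $W^{m,1}(\R^3)$. In the other direction, Mandache \cite{M01} showed that for real coefficients of class $C^m$ the exponent is at most $m(2d-1)/d$; his example with exponent $m$ is a complex potential. In the model (\ref{data}), with $\gamma\in H^\alpha$ and supremum norm loss, \cite{AN19} shows that some positive exponent can be attained and that none above $\alpha(2d-1)/d$ can. To our knowledge, the leading constant has not been determined in any of these settings.

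We determine the exponent on every smooth domain, and the leading constant on balls. Let $\OO$ be the unit ball, let $\gamma-1$ be supported in $\bar\OO$ with $\|\nabla^\alpha\gamma\|_{L^2(\R^d)}\le R$, and put $L=\log(1/\eps)$. We show that, as $\eps\to0$,
\begin{align}
\inf_{\tilde\gamma}\sup_\gamma\E\|\tilde\gamma-\gamma\|_{L^2}&\sim R\Big(\frac{\pi}{4L}\Big)^{\alpha},\label{intro1}\\
\inf_{\tilde\gamma}\sup_\gamma\E|\tilde\gamma(x)-\gamma(x)|&\sim KR\Big(\frac{\pi(1-|x|^2)}{4L}\Big)^{\alpha-d/2},
\qquad K^2:=\frac{|S^{d-1}|}{(2\pi)^d(2\alpha-d)}.\label{intro2}
\end{align}
The supremum norm risk is given by (\ref{intro2}) with $x=0$. These statements concern the full non-linear problem, and $R$ need not be small.

Our estimators and their analysis follow the scheme of Nickl, van de Geer and Wang \cite{NGW20}, which was developed for regression with interior observations of an elliptic equation. One first shows that a penalised least squares estimator fits the forward data well while staying bounded in $H^\alpha$. One then passes to the coefficient through a stability estimate, so that no source condition is needed. To obtain a constant in this way, both steps must be sharp on the logarithmic scale. The first has to give a prediction error $\eps^{1-\eta}$ with $\eta$ arbitrarily small. The second has to identify the exact exponential cost of recovering a frequency $\xi$ at a point $x$, which we show to be $\exp(\frac\pi4(1-|x|^2)|\xi|)$. Most of the paper is devoted to this second step and to its converse.

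Section \ref{sec-det} states the deterministic results and Section \ref{sec-stat} the statistical ones, with a discussion of related work in Section \ref{sec-rem}. They are proved in Section \ref{sec-pf}, using the PDE estimates of Section \ref{sec-pde} and the construction of Section \ref{sec-tr}.

\subsection{Notation and preliminaries}

We write $\hat F(\xi)=\int e^{-ix\cdot\xi}F(x)dx$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The operator $P_\rho$ multiplies $\hat F$ by the indicator of $\{|\xi|\le\rho\}$. For integer $\alpha$ we set
\[
|F|_\alpha:=\|\nabla^\alpha F\|_{L^2(\R^d)}=\|(-\Delta)^{\alpha/2}F\|_{L^2(\R^d)}.
\]
On functions supported in $\bar\OO$ this is equivalent to the $H^\alpha$-norm. For $p\in C_c^\infty(\R^{2d})$, $\Op_\rho(p)=p(x,-i\nabla/\rho)$ is the standard semiclassical quantisation with parameter $1/\rho$.

The $\phi_j$ are taken real and orthonormal, with $(1-\Delta_{\partial\OO})\phi_j=w_j\phi_j$. By Weyl's law $w_j\asymp j^{2/(d-1)}$. Pairings on $\partial\OO$ are bilinear, and an operator $T$ is identified with the array $T_{jk}=\langle T\phi_j,\phi_k\rangle$. For $t\in\R$ let
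\[
\langle S,T\rangle_{(t)}=\sum_{j,k}(w_jw_k)^{-t}S_{jk}T_{jk}.
\]
Then $\|\cdot\|_{(t)}$ is the Hilbert--Schmidt norm from $H^t(\partial\OO)$ to $H^{-t}(\partial\OO)$. We write $\|\cdot\|_*$ for the operator norm from $H^{1/2}$ to $H^{-1/2}$, and fix $t_0=(d+1)/2$. Since $\sum_j w_j^{-d/2}<\infty$,
\begin{equation}\label{norms}
\|T\|_{(t_0)}\lesssim\|T\|_*\le\|T\|_{(1/2)},\qquad \E\|W\|_{(t_0)}^2<\infty.
\end{equation}

Balls are open, and $\BB$ is the unit ball. For a ball $B$ with centre $c$ and radius $r$ define
\[
\ell_B(x)=\frac{r^2-|x-c|^2}{r},\qquad x\in B.
\]
The hyperbolic metric is $2|dx|/\ell_B(x)$ on $B$, and $|dy|/y_d$ on $\R^d_+=\{y_d>0\}$. M\"obius maps between such domains are isometries, and can be chosen to send a given point and direction to any other. If $\Phi$ is a M\"obius map with conformal factor $|\Phi'|$, the substitution
\begin{equation}\label{kelvin}
u\mapsto|\Phi'|^{(d-2)/2}\,u\circ\Phi,\qquad q\mapsto|\Phi'|^2\,q\circ\Phi
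\end{equation}
preserves the equation $\Delta u=qu$ and all integrals of the form $\int qu_1u_2$.

\section{The resolution of the Dirichlet-to-Neumann map}\label{sec-det}

\subsection{Parameter spaces and loss functions}

Throughout, $\alpha>d/2+4$ is an integer, $s=\alpha-2$, $\gamma_{\min}\in(0,1)$, and $D\subseteq\OO$ is a non-empty open set. For $R>0$ we put
\begin{align*}
\Gamma(D)&=\{\gamma:\ \gamma-1\in H^\alpha(\R^d),\ \supp(\gamma-1)\subseteq\bar D,\ \gamma\ge\gamma_{\min}\},\\
\Gamma_R(D)&=\{\gamma\in\Gamma(D):\ |\gamma-1|_\alpha\le R\}.
\end{align*}
Fix any two balls with $B_-\subseteq D\subseteq\OO\subseteq B_+$. We consider three loss functions $\n$. Each comes with an exponent $\nu$, a constant $\kappa$ and two lengths $\ell_\pm$, where $K$ is as in (\ref{intro2}):
\begin{center}
\begin{tabular}{l|c|c|c}
$\n(F)$&$\nu$&$\kappa$&$\ell_\pm$\\\hline
$\|F\|_{L^2(\OO)}$&$\alpha$&$1$&radius of $B_\pm$\\
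$\|F\|_{L^\infty(\OO)}$&$\alpha-d/2$&$K$&radius of $B_\pm$\\
$|F(x)|$, for fixed $x\in B_-$&$\alpha-d/2$&$K$&$\ell_{B_\pm}(x)$
\end{tabular}
\end{center}
The constants in our results are
\[
S_\pm:=\kappa R\,(\pi\ell_\pm/4)^\nu .
\]
If $D=\OO$ is a ball we take $B_-=B_+=\OO$, and then $S_-=S_+$.

\subsection{Results}

The first theorem says that frequencies below a threshold, which depends on position, are determined up to an error of smaller order than $\rho^{-\alpha}$.

\begin{thm}\label{thm-stab}
Let $B$ be a ball containing $\bar\OO$, let $\chi\in C_c^\infty(B)$ be real, and let $\beta>\frac\pi4\max_{\supp\chi}\ell_B$. For each $R>0$ there is a constant $C$ such that for all $\gamma_1,\gamma_2\in\Gamma_R(\OO)$ and all $\rho\ge1$,
\begin{equation}\label{stab}
\|P_\rho[\chi(\gamma_1-\gamma_2)]\|_{L^2(\R^d)}\le Ce^{\beta\rho}\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_{(t_0)}+C\rho^{-\alpha-1/2}.
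\end{equation}
\end{thm}

The second theorem says that any radial profile with frequencies above the threshold can be hidden from the boundary.

\begin{thm}\label{thm-inv}
Let $B$ be a ball with $\bar B\subset D$ and let $x_0\in B$. Let $f$ be a real radial Schwartz function with $\hat f=0$ on $\BB$. For all large $\rho$ there is $\gamma_\rho\in\Gamma(D)$ such that, for every $t\in\R$,
\begin{equation}\label{invis}
\|\Lambda_{\gamma_\rho}-\Lambda_1\|_{(t)}\le C_t\exp\big(-\tfrac\pi4\ell_B(x_0)\rho\big).
\end{equation}
Moreover the functions $F_\rho:=\rho^{\alpha-d/2}(\gamma_\rho-1)(x_0+\cdot/\rho)$ satisfy $|F_\rho-f|_\alpha\to0$, and converge to $f$ weakly in $H^\alpha(\R^d)$, as $\rho\to\infty$.
\end{thm}

Together the two theorems give the asymptotics of the modulus of conditional stability
\[
\omega(\delta):=\sup\{\n(\gamma_1-\gamma_2):\ \gamma_1,\gamma_2\in\Gamma_R(D),\ \|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_*\le\delta\}.
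\]

\begin{cor}\label{cor-mod}
For each of the three losses and each $R>0$,
\[
2S_-\le\liminf_{\delta\to0}\,(\log\tfrac1\delta)^\nu\omega(\delta)\le\limsup_{\delta\to0}\,(\log\tfrac1\delta)^\nu\omega(\delta)\le2S_+.
\]
If $D=\OO$ is a ball, then $\omega(\delta)\sim2S_+(\log\frac1\delta)^{-\nu}$.
\end{cor}

\section{Results for the white noise model}\label{sec-stat}

\subsection{The estimators}

Write $\G(\gamma)=\Lambda_\gamma-\Lambda_1$ and $L=\log(1/\eps)$. Let $\mathbb P_\gamma^\eps$ be the law of the data (\ref{data}), with expectation $\E_\gamma^\eps$. Fix $\eta\in(0,1/2)$ and consider the criterion
\begin{equation}\label{J}
\mathscr J(\gamma)=2\langle Y,\G(\gamma)\rangle_{(t)}-\|\G(\gamma)\|_{(t)}^2-\lambda^2|\gamma-1|_\alpha^2,\qquad\lambda=\eps^{1-\eta},
\end{equation}
in either of the following two cases.
\begin{enumerate}
\item[(a)] $\bar D\subset\OO$ and $t=0$. This is the setting of \cite{AN19}, and $\mathscr J$ is the penalised log-likelihood of \cite{NGW20}.
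\item[(b)] $D\subseteq\OO$ is arbitrary and $t=t_0$. Now $\gamma$ may vary up to the boundary, and high boundary frequencies receive less weight.
\end{enumerate}
Let $\bar\gamma$ be a measurably chosen maximiser of $\mathscr J$ over $\Gamma(D)$. Its existence is part of Proposition \ref{prop-fwd}.

Given $\beta>\pi\ell_+/4$, we can choose $B$ and $\chi$ as in Theorem \ref{thm-stab} such that
\begin{equation}\label{chi}
0\le\chi\le1,\qquad\n(F-\chi F)=0\ \text{ for all }F.
\end{equation}
Indeed, let $B$ be a slight concentric enlargement of $B_+$. For the two global losses take $\chi=1$ on $\bar\OO$. For the loss at $x$ take $\chi(x)=1$, with support close to $x$. We then define
\begin{equation}\label{filter}
\tilde\gamma=1+P_\rho[\chi(\bar\gamma-1)],\qquad\rho=(1-2\eta)L/\beta.
\end{equation}
Neither estimator requires knowledge of $R$.

\subsection{Risk bounds}

\paragraph{Upper bounds.} The penalised least squares estimator attains the optimal rate. After the cut-off it attains the constant $S_+$, up to a factor that tends to one as $\eta\to0$ and $\beta\to\pi\ell_+/4$.

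\begin{thm}\label{thm-up}
In both cases (a) and (b), for each loss and each $R>0$, as $\eps\to0$,
\begin{align}
\sup_{\gamma_0\in\Gamma_R(D)}\E_{\gamma_0}^\eps\n(\bar\gamma-\gamma_0)&=O(L^{-\nu}),\label{up1}\\
\sup_{\gamma_0\in\Gamma_R(D)}\E_{\gamma_0}^\eps\n(\tilde\gamma-\gamma_0)&\le(1+o(1))\,\kappa R\Big(\frac{\beta}{(1-2\eta)L}\Big)^\nu.\label{up2}
\end{align}
\end{thm}

\paragraph{Lower bounds and the minimax risk.} Let
\[
\mathcal R(\eps)=\inf_{\check\gamma}\sup_{\gamma_0\in\Gamma_R(D)}\E_{\gamma_0}^\eps\n(\check\gamma-\gamma_0),
\]
where $\check\gamma$ runs over all estimators based on (\ref{data}).

\begin{thm}\label{thm-mm}
For each of the three losses and each $R>0$,
\[
S_-\le\liminf_{\eps\to0}L^\nu\mathcal R(\eps)\le\limsup_{\eps\to0}L^\nu\mathcal R(\eps)\le S_+.
\]
If $D=\OO$ is a ball, then $\mathcal R(\eps)\sim S_+L^{-\nu}$. For the unit ball this gives (\ref{intro1}) and (\ref{intro2}).
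\end{thm}

In particular, for the values of $\alpha$ considered here, the supremum norm exponent left undetermined in \cite{AN19} equals $\alpha-d/2$.

\subsection{Remarks and related work}\label{sec-rem}

\begin{rem}[Stability estimates]
Exponents that grow with the smoothness were obtained for potentials in \cite{N11,IN14}. Our Lemma \ref{lem-low}, which already gives the right order, is a result of that type. It treats products of solutions as a perturbed Fourier system, as is done in \cite{HH01,AS19}. However, solutions with linear phases cost at least $e^{|\xi|}$ on the unit ball, so they lead to the constant $1$ in place of $\pi/4$.

We reach $\pi/4$ with the weight $\arg(y_1+iy_d)$. This is a limiting Carleman weight in the sense of \cite{KSU07}, and it appears in the classification of \cite{DKSU09}. The inverse operator in Lemma \ref{lem-cgo} combines H\"ahner's shifted Fourier series \cite{H96} with separation of variables as in \cite{KSaU11}. The new step is to use a $d$-parameter M\"obius family of these solutions as an elliptic Fourier integral operator.
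\end{rem}

\begin{rem}[Instability]
The instability results for real coefficients in \cite{M01,KRS21} compare metric entropies; see also \cite{SJ26} on entropy and singular value counts for this problem. We instead prescribe the profile of the perturbation and cancel its multiple scattering by a fixed point argument. For this we write the Dirichlet-to-Neumann eigenvalues of a radial potential as the moments of a measure. That representation is a form of Simon's $A$-function \cite{S99}, and was developed for Calder\'on's problem in \cite{DMMN}.
\end{rem}

\begin{rem}[Depth and hyperbolic geometry]
The loss of resolution with depth has been studied for linearised problems \cite{D92,P02,NUW09} and for the detection of inclusions \cite{AS17,GH20}. The relevance of hyperbolic geometry was observed in \cite{BC96,P02}, and Kelvin transforms are used in \cite{GH20}. Optimal Lipschitz constants for a linearised problem on special subspaces are found in \cite{Lin26}. Formula (\ref{intro2}) gives the exact dependence on depth for the non-linear problem over a full Sobolev ball.
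\end{rem}

\begin{rem}[Exact constants, and what remains open]
Exact minimax constants go back to Pinsker \cite{P80}. In linear severely ill-posed problems the bias dominates the risk, see \cite{GK99}, and the same happens here. In case (b) the noise has finite norm, so the first step of the analysis is close to the deterministic argument of \cite{CY00}. We do not determine the constant when $\OO$ is not a ball or when $D\ne\OO$. We have not tried to optimise the condition on $\alpha$, and we make no claim about the cost of computing $\bar\gamma$.
\end{rem}

\section{Proofs of the main results}\label{sec-pf}

\subsection{Reduction to potentials}\label{sec-red}

For $\gamma_1,\gamma_2\in\Gamma_R(\OO)$ put
\[
v_j=\sqrt{\gamma_j},\qquad q_j=\Delta v_j/v_j,\qquad h=q_1-q_2,\qquad\delta=\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_{(t_0)}.
\]
The functions $v_j-1$ are bounded in $H^\alpha(\R^d)\subset C^4$. The $q_j$ are bounded in $H^s(\R^d)$ and supported in $\bar\OO$. These bounds, and all implicit constants in Sections \ref{sec-pf1} and \ref{sec-pde}, are uniform over $\Gamma_R(\OO)$.

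We have $\nabla\cdot(\gamma_j\nabla(u/v_j))=v_j(\Delta-q_j)u$, and $v_j=1$, $\nabla v_j=0$ on $\partial\OO$. So $\Lambda_{\gamma_j}$ is also the Dirichlet-to-Neumann map of $\Delta-q_j$. If $u_j\in H^1(\OO)$ solve $\Delta u_j=q_ju_j$, Green's formula gives Alessandrini's identity
\begin{equation}\label{aless}
\int_\OO hu_1u_2=\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})u_1,u_2\rangle.
\end{equation}
Since $t_0\le s-1/2$, the trace theorem yields
\begin{equation}\label{aless2}
\Big|\int_\OO hu_1u_2\Big|\lesssim\delta\,\|u_1\|_{H^s(\OO)}\|u_2\|_{H^s(\OO)}.
\end{equation}

\subsection{Proof of Theorem \ref{thm-stab}}\label{sec-pf1}

We may assume that $\rho$ is large, because the left side of (\ref{stab}) is bounded.

1. Let $f=P_\rho f$ be real with $\|f\|_{L^2}=1$. Solve
\[
(\Delta-q_2)\zeta=(v_1+v_2)\chi f\ \text{ on }B,\qquad\zeta=0\ \text{ on }\partial B.
\]
This is a conductivity equation for $\zeta/v_2$, so it has a solution with $\|\zeta\|_{H^2(B)}\lesssim1$. Let $\chi_1\in C_c^\infty(B)$ equal $1$ on $\bar\OO$, and set $U=\chi_1v_1\zeta$. The function $v_1-v_2$ is supported in $\bar\OO$ and satisfies $(\Delta-q_2)(v_1-v_2)=hv_1$. Hence
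\begin{equation}\label{dual}
\int\chi(\gamma_1-\gamma_2)f=\int(v_1-v_2)(\Delta-q_2)\zeta=\int hU .
\end{equation}
Moreover $\|U\|_{H^2}\lesssim1$ and $\Delta U=\chi bf+V$, where
\[
b=\chi_1v_1(v_1+v_2),\qquad V=\chi_1v_1q_2\zeta+2\nabla(\chi_1v_1)\cdot\nabla\zeta+\zeta\Delta(\chi_1v_1)
\]
satisfy $\|b\|_{H^\alpha}+\|V\|_{H^1}\lesssim1$.

2. Choose $a>1$ with $\frac\pi4a^2\max_{\supp\chi}\ell_B<\beta$. Choose $c\in(0,1)$ with $cC_0\le\beta$, where $C_0$ is the constant of Lemma \ref{lem-low}. That lemma, applied at frequency $c\rho$, gives
\begin{equation}\label{low2}
\|P_{c\rho}h\|_{H^{-2}}\lesssim e^{\beta\rho}\delta+\rho^{-\alpha-1},\qquad\|h\|_{L^2}\lesssim e^{\beta\rho}\delta+\rho^{2-\alpha}.
\end{equation}
Take a smooth radial partition of unity $\varphi_0+\varphi_1+\varphi_2=1$ with supports in $\{|\xi|\le c\}$, $\{c/2\le|\xi|\le a^2\}$ and $\{|\xi|\ge a\}$, respectively. With $M_i=\varphi_i(-i\nabla/\rho)$ we have
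\[
U=M_0U+\Delta^{-1}M_1(\chi bf)+\Delta^{-1}\big[M_2(\chi bf)+(M_1+M_2)V\big].
\]

3. The first term contributes at most $C\|P_{c\rho}h\|_{H^{-2}}$ to (\ref{dual}). For the third term, $\|(M_1+M_2)V\|_{L^2}\lesssim\rho^{-1}$. Also, since $\hat f$ is supported in $\{|\xi|\le\rho\}$, Young's inequality gives
\[
\|M_2(\chi bf)\|_{L^2}\lesssim\int_{|\xi|\ge(a-1)\rho}|\widehat{\chi b}(\xi)|\,d\xi\lesssim\rho^{-1}.
\]
So the third term contributes at most $C\rho^{-3}\|h\|_{L^2}$. The second term contributes
\[
-\rho^{-2}\int bf\,\Op_\rho(p)h,\qquad p(x,\xi)=\chi(x)\varphi_1(\xi)|\xi|^{-2}.
\]
By the choice of $a$, Proposition \ref{prop-mic} applies to $p$, and bounds this by $C(e^{\beta\rho}\delta+\rho^{-5/2}\|h\|_{L^2})$. We insert (\ref{low2}) in the three bounds and take the supremum over $f$. This proves (\ref{stab}).\qed

\subsection{Proof of Theorem \ref{thm-inv}}

Write $\ell=\ell_B(x_0)$, $E_\rho=e^{-\pi\ell\rho/4}$ and $f_\rho=\rho^{d/2-\alpha}f(\rho(\cdot-x_0))$.

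1. Let $\Phi$ be a M\"obius map of $B$ onto $\BB$ with $\Phi(x_0)=0$. It is smooth near $\bar B$, and $\ell\Phi'(x_0)$ is an orthogonal matrix. Apply Proposition \ref{prop-tr} with frequency $\ell\rho$ and profile $g=\frac12\ell^{\alpha-d/2}\Delta f$, and transplant the potential to $B$ by (\ref{kelvin}). We obtain a real $q\in H^s(\R^d)$, supported in $\bar B$, such that
\begin{equation}\label{transp}
\Big|\int_Bquu^0\Big|\lesssim E_\rho\|u\|_{H^1(B)}\|u^0\|_{H^1(B)}\qquad\text{whenever }\Delta u=qu,\ \Delta u^0=0\text{ on }B.
\end{equation}
Transplantation is bounded on the $H^s$ functions supported in $\bar\BB$. Approximating $g$ in $H^s$ by radial test functions and using Lemma \ref{lem-scale}, we find
\begin{equation}\label{qf}
\|q-\tfrac12\Delta f_\rho\|_{H^s}\to0 .
\end{equation}
In particular $q$ is bounded in $H^s$, and $q\to0$ in $H^{s-1}\subset L^\infty$.

2. Let $u$ solve $\Delta u=qu$ on $\OO$ with $u=1$ on $\partial\OO$. As $H^{s-1}$ is an algebra, a Neumann series gives $\|u-1\|_{H^{s+1}(\OO)}\to0$. With $G$ the Dirichlet Green function of $-\Delta$ on $\OO$,
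\[
u(x)-1=-\int_BG(x,\cdot)\,qu .
\]
For $x\notin\bar B$ the function $G(x,\cdot)$ is harmonic on $B$. So (\ref{transp}) shows that $u-1=O(E_\rho)$ locally uniformly on $\OO\setminus\bar B$. The same holds for all derivatives, because $u$ is harmonic there.

Let $\chi\in C_c^\infty(D)$ equal $1$ near $\bar B$, and define
\[
v=1+\chi(u-1),\qquad\gamma_\rho=v^2.
\]
Then $v-1\to0$ in $H^{s+1}$, and $\Delta v=qv+O(E_\rho)$ in $H^s$, with an error supported in $\supp\nabla\chi$. Hence $\gamma_\rho\in\Gamma(D)$ for large $\rho$, and
\[
\Delta\gamma_\rho=2v\Delta v+2|\nabla v|^2=2q+o(1)\quad\text{in }H^s.
\]
By (\ref{qf}) we get $|F_\rho-f|_\alpha=|\gamma_\rho-1-f_\rho|_\alpha\to0$.

3. The potential $q_\rho=\Delta v/v$ equals $q$ on $B$ and is $O(E_\rho)$ elsewhere. Let $D'$ be open with $\supp\chi\subset D'$ and $\overline{D'}\subset\OO$. Let $u_j^0$ be the harmonic extension of $\phi_j$, and let $u_j$ solve $\Delta u_j=q_\rho u_j$ with the same boundary values. The Poisson kernel is smooth on $\overline{D'}\times\partial\OO$, so
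\begin{equation}\label{poisson}
\|u_j^0\|_{H^1(D')}\le C_Nw_j^{-N}\qquad\text{for every }N.
\end{equation}
Since $(\Delta-q_\rho)(u_j-u_j^0)=q_\rho u_j^0$ and $\|q_\rho\|_\infty\to0$, the same bound holds for $u_j$. By (\ref{aless}) and (\ref{transp}),
\[
|\G(\gamma_\rho)_{jk}|=\Big|\int q_\rho u_ju_k^0\Big|\le C_NE_\rho(w_jw_k)^{-N}.
\]
This gives (\ref{invis}).

4. Apply Theorem \ref{thm-stab} to the pair $(\gamma_\rho,1)$, with a cut-off equal to $1$ on $\bar\OO$ and at frequency $c\rho$, where $c>0$ is small. By (\ref{invis}), $\|P_{c\rho}(\gamma_\rho-1)\|_{L^2}\lesssim\rho^{-\alpha}$. The remaining frequencies obey the same bound because $|\gamma_\rho-1|_\alpha\lesssim1$. So $F_\rho$ is bounded in $L^2$, and hence in $H^\alpha$. Every weak limit point $F\in H^\alpha(\R^d)$ satisfies $|F-f|_\alpha=0$, that is, $F=f$.\qed

\subsection{The prediction error}

For $\gamma_0\in\Gamma_R(D)$ put $\tau^2=\|\G(\bar\gamma)-\G(\gamma_0)\|_{(t)}^2+\lambda^2|\bar\gamma-1|_\alpha^2$.

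\begin{prop}\label{prop-fwd}
In cases (a) and (b), $\mathscr J$ almost surely has a maximiser over $\Gamma(D)$. There are $c,C>0$ such that for all small $\eps$, all $\gamma_0\in\Gamma_R(D)$ and all $x\ge1$,
\begin{equation}\label{fwd}
\mathbb P_{\gamma_0}^\eps\big(\tau^2\ge2\lambda^2(R^2+x^2)\big)\le C\exp(-cx^2\eps^{-2\eta}).
\end{equation}
\end{prop}

In case (a) we use the $M$-estimation theorem of \cite[Section 4.1]{NGW20}, which builds on \cite{vdG01}. We need the following special case. Let $H(\cdot)$ be the metric entropy of $\G(\Gamma(D))$ for $\|\cdot\|_{(0)}$. Suppose that $\Psi(r)\ge r+\int_0^{2r}H^{1/2}(u)\,du$ and that $\Psi(r)/r^2$ is non-increasing. Then there are universal constants $c_1,c_2$ such that
\begin{equation}\label{ngw}
r^2\ge c_1\eps\Psi(r)\quad\Longrightarrow\quad\mathbb P_{\gamma_0}^\eps\big(\tau^2\ge2(\lambda^2|\gamma_0-1|_\alpha^2+r^2)\big)\le c_2e^{-r^2/(c_1\eps)^2}.
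\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-fwd}]
1. We first show that in case (a)
\begin{equation}\label{smooth}
\sup_{\gamma\in\Gamma(D)}\|\G(\gamma)\|_{(-N)}<\infty\qquad\text{for every }N.
\end{equation}
Let $\chi\in C_c^\infty(\OO)$ equal $1$ near $\bar D$, and let $D'\supset\supp\chi$ be open with $\overline{D'}\subset\OO$. Let $u^0$ be the harmonic extension of a real $g$, and let $u$ solve (\ref{cond}). By Dirichlet's principle,
\[
\langle\Lambda_\gamma g,g\rangle\le\int|\nabla((1-\chi)u^0)|^2.
\]
On the other hand $\gamma|\nabla u|^2\ge2\nabla u\cdot\nabla u^0-\gamma^{-1}|\nabla u^0|^2$ and $\int\nabla u\cdot\nabla u^0=\int|\nabla u^0|^2$, so
\[
\langle\Lambda_\gamma g,g\rangle\ge\int(2-\gamma^{-1})|\nabla u^0|^2 .
\]
Hence $|\langle\G(\gamma)g,g\rangle|\lesssim\|u^0\|_{H^1(D')}^2$ uniformly in $\gamma\in\Gamma(D)$. Polarisation and (\ref{poisson}) give (\ref{smooth}).

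2. Weak convergence in $H^\alpha$ within $\Gamma(D)$ implies uniform convergence. It therefore implies convergence of $\G(\gamma)$ in $\|\cdot\|_*$ and in $\|\cdot\|_{(t_0)}$. In case (a), interpolation with (\ref{smooth}) gives convergence in $\|\cdot\|_{(-t_0)}$ as well. Almost surely $\|Y\|_{(t_0)}<\infty$. So in both cases the sum of the first two terms of (\ref{J}) is bounded above and weakly sequentially continuous. The penalty is coercive and weakly lower semicontinuous, and $\Gamma(D)$ is weakly closed. Thus a maximiser exists.

3. In case (a), by (\ref{smooth}), the entries with $w_jw_k>C_Nu^{-2/N}$ contribute at most $u/2$ to $\|\G(\gamma)\|_{(0)}$. There are $O(u^{-2(d-1)/N})$ other entries. Covering a ball of that dimension and taking $N$ large, we find $H(u)\lesssim u^{-2\eta}$. We may therefore take $\Psi(r)=r+Cr^{1-\eta}$. Since $\lambda^{1+\eta}/\eps=\eps^{-\eta^2}\to\infty$, (\ref{ngw}) applies with $r=x\lambda$ and gives (\ref{fwd}).

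4. In case (b) let $Z=\|W\|_{(t_0)}$. The inequality $\mathscr J(\bar\gamma)\ge\mathscr J(\gamma_0)$ gives $\tau^2\le\lambda^2R^2+2\eps Z\tau$, and hence $\tau^2\le2\lambda^2R^2+4\eps^2Z^2$. By (\ref{norms}), $Z$ is the norm of a Gaussian vector in a Hilbert space. It thus has Gaussian tails, and (\ref{fwd}) follows.
\end{proof}

\subsection{Proofs of Corollary \ref{cor-mod} and Theorems \ref{thm-up} and \ref{thm-mm}}

1. \emph{Two elementary bounds.} Note that $K^2=(2\pi)^{-d}\int_{|\xi|>1}|\xi|^{-2\alpha}d\xi$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{bern}
\n(P_\rho F)\lesssim\rho^{\alpha-\nu}\|P_\rho F\|_{L^2},\qquad\n((1-P_\rho)F)\le\kappa\rho^{-\nu}|(1-P_\rho)F|_\alpha .
\end{equation}
Let $\beta>\pi\ell_+/4$, let $\chi$ be as in (\ref{chi}), and let $F\in H^\alpha$ be supported in $\bar\OO$. The difference $\nabla^\alpha(\chi F)-\chi\nabla^\alpha F$ has $H^1$-norm at most $C|F|_\alpha$. So $|(1-P_\rho)(\chi F)|_\alpha\le(1+C/\rho)|F|_\alpha$, and
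\begin{equation}\label{bias}
\n(F-P_\rho(\chi F))\le\kappa\rho^{-\nu}(1+C/\rho)|F|_\alpha.
\end{equation}

2. \emph{Upper bound in Corollary \ref{cor-mod}.} Let $\gamma_1,\gamma_2$ be as in the definition of $\omega(\delta)$, and take $\rho=(1-\eta)\log(1/\delta)/\beta$. By Theorem \ref{thm-stab}, (\ref{norms}) and (\ref{bern}),
\[
\n(P_\rho[\chi(\gamma_1-\gamma_2)])\lesssim\rho^{\alpha-\nu}\delta^\eta+\rho^{-\nu-1/2}=o(\rho^{-\nu}).
\]
Adding (\ref{bias}) for $F=\gamma_1-\gamma_2$ gives $\omega(\delta)\le(2+o(1))\kappa R\rho^{-\nu}$. Now let $\eta\to0$ and $\beta\to\pi\ell_+/4$.

3. \emph{Proof of Theorem \ref{thm-up}.} Let $R'=(2R^2+2)^{1/2}$. On the event $\{\tau\le\lambda R'\}$ we have $\bar\gamma\in\Gamma_{R'}(D)$ and $\|\Lambda_{\bar\gamma}-\Lambda_{\gamma_0}\|_{(t_0)}\le R'\eps^{1-\eta}$. With $\rho$ from (\ref{filter}) we have $e^{\beta\rho}\eps^{1-\eta}=\eps^\eta$. So, on this event, Theorem \ref{thm-stab} and (\ref{bern}) give
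\[
\n(P_\rho[\chi(\bar\gamma-\gamma_0)])\lesssim\rho^{-\nu-1/2}.
\]
Adding (\ref{bias}) for $F=\bar\gamma-\gamma_0$ gives $\n(\bar\gamma-\gamma_0)\lesssim\rho^{-\nu}$. Next, with $F_0=\gamma_0-1$,
\[
\tilde\gamma-\gamma_0=P_\rho[\chi(\bar\gamma-\gamma_0)]-\big(F_0-P_\rho(\chi F_0)\big).
\]
So (\ref{bias}) for $F_0$ gives $\n(\tilde\gamma-\gamma_0)\le(1+o(1))\kappa R\rho^{-\nu}$. On the complementary event both losses are at most $C(R+\tau/\lambda)$. By (\ref{fwd}) this event contributes $O(\exp(-c\eps^{-2\eta}))$ to the risk. This proves (\ref{up1}) and (\ref{up2}). Letting $\eta\to0$ and $\beta\to\pi\ell_+/4$ gives the upper bound in Theorem \ref{thm-mm}.

4. \emph{Lower bounds.} Let $B$ be concentric with $B_-$ and slightly smaller. Let $x_0$ be its centre for the global losses, and $x_0=x$ for the loss at $x$. Then $\ell=\ell_B(x_0)$ is as close to $\ell_-$ as we wish. Take $f$ as in Theorem \ref{thm-inv} with $|f|_\alpha<R$, and let $\gamma^\pm$ be the conductivities belonging to $\pm f$. They lie in $\Gamma_R(D)$ for large $\rho$. By the weak convergence in Theorem \ref{thm-inv},
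\[
\liminf_{\rho\to\infty}\rho^\alpha\|\gamma^+-\gamma^-\|_{L^2}\ge2\|f\|_{L^2},\qquad\rho^{\alpha-d/2}(\gamma^+-\gamma^-)(x_0)\to2f(0).
\]
The ratio $\|f\|_{L^2}/|f|_\alpha$ approaches $1$ when $\hat f$ concentrates near the unit sphere. The ratio $f(0)/|f|_\alpha$ approaches $K$ when $\hat f$ approximates a multiple of $|\xi|^{-2\alpha}1_{\{|\xi|>1\}}$. So for any $\kappa'<\kappa$ we can arrange that $\n(\gamma^+-\gamma^-)\ge2\kappa'R\rho^{-\nu}$ for large $\rho$.

Now take $\rho=4(L+\log L)/(\pi\ell)$. By (\ref{invis}), $\|\Lambda_{\gamma^+}-\Lambda_{\gamma^-}\|_{(0)}\lesssim\eps/L$. With $\eps=\delta$, and using (\ref{norms}), this proves the lower bound in Corollary \ref{cor-mod}.

In the model (\ref{data}), the Kullback--Leibler divergence between $\mathbb P^\eps_{\gamma^+}$ and $\mathbb P^\eps_{\gamma^-}$ is $\|\Lambda_{\gamma^+}-\Lambda_{\gamma^-}\|_{(0)}^2/(2\eps^2)$. It tends to zero, and so does their total variation distance. For any estimator $\check\gamma$, the triangle inequality gives
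\[
\sum_\pm\E^\eps_{\gamma^\pm}\n(\check\gamma-\gamma^\pm)\ge\n(\gamma^+-\gamma^-)\int d\mathbb P^\eps_{\gamma^+}\wedge d\mathbb P^\eps_{\gamma^-}\ge(2-o(1))\kappa'R\rho^{-\nu}.
\]
Letting $\kappa'\to\kappa$ and $\ell\to\ell_-$ completes the proof of Theorem \ref{thm-mm}.\qed

\section{Estimates for the difference of two potentials}\label{sec-pde}

We keep the notation of Section \ref{sec-red}, and $B$ is a ball containing $\bar\OO$.

\subsection{Linear phases}

We recall the solutions of Sylvester and Uhlmann \cite{SU87}, see also \cite{H96}. Let $s>d/2$ and let $q$ range over a bounded set of $H^s$ functions supported in $\bar\OO$. For all $\zeta\in\mathbb C^d$ with $\zeta\cdot\zeta=0$ and $|\zeta|$ large, the equation $\Delta u=qu$ has a solution $u=e^{i\zeta\cdot x}(1+r)$ on $B$ with $\|r\|_{H^s(B)}\lesssim|\zeta|^{-1}$.

\begin{lem}\label{lem-low}
There is a constant $C_0$ such that for all large $\rho$,
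\[
\|P_\rho h\|_{H^{-2}}\lesssim e^{C_0\rho}\delta+\rho^{-\alpha-1},\qquad\|h\|_{L^2}\lesssim e^{C_0\rho}\delta+\rho^{2-\alpha}.
\]
\end{lem}

\begin{proof}
Let $|\xi|\le\rho$. Since $d\ge3$, there are orthonormal vectors $e,e'$ orthogonal to $\xi$. Use the solutions above for $q_1,q_2$ with
\[
\zeta_{1,2}=-\xi/2\pm\big((\rho^2-|\xi|^2/4)^{1/2}e+i\rho e'\big).
\]
On $\OO$ their product is $e^{-ix\cdot\xi}(1+r_\xi)$, where after a cut-off $\|r_\xi\|_{H^s(\R^d)}\lesssim\rho^{-1}$. By (\ref{aless2}),
\[
|\hat h(\xi)|\lesssim e^{C\rho}\delta+|(\hat h*\hat r_\xi)(\xi)|.
\]
We use $\langle\xi\rangle^{-2}\le2\langle\xi-k\rangle^{-2}\langle k\rangle^2$ and the Cauchy--Schwarz inequality to get
\[
\langle\xi\rangle^{-4}|(\hat h*\hat r_\xi)(\xi)|^2\lesssim\rho^{-2}\int\langle\xi-k\rangle^{-4}|\hat h(\xi-k)|^2\langle k\rangle^{4-2s}dk .
\]
As $2s-4>d$, integration over $|\xi|\le\rho$ yields
\[
\|P_\rho h\|_{H^{-2}}\lesssim e^{C'\rho}\delta+\rho^{-1}\|h\|_{H^{-2}}.
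\]
Also $\|h\|_{H^{-2}}\le\|P_\rho h\|_{H^{-2}}+C\rho^{-\alpha}$, because $h$ is bounded in $H^{\alpha-2}$. For large $\rho$ the term $\rho^{-1}\|P_\rho h\|_{H^{-2}}$ can be absorbed, which proves the first bound. The second follows from $\|h\|_{L^2}\lesssim\rho^2\|P_\rho h\|_{H^{-2}}+\rho^{-s}$.
\end{proof}

\subsection{Angular phases}

Write $y=(y_1,y'',y_d)$ with $y''\in\R^{d-2}$, and put $z=y_1+iy_d$. On $\R^d_+$ we take $\arg z\in(0,\pi)$ and $\arg\bar z=-\arg z$. In this subsection and the next, $\tau$ is a real parameter.

\begin{lem}\label{lem-cgo}
Let $\Omega$ be a ball with $\bar\Omega\subset\R^d_+$, and let $q$ range over a bounded set of real $H^s$ functions supported in $\bar\Omega$. For $|\tau|$ large, the equation $\Delta u=qu$ has solutions on $\R^d_+$ of each of the forms
\[
z^{i\tau}(1+r)\quad\text{and}\quad\bar z^{\,i\tau}(1+r),\qquad\text{with }\ \|r\|_{H^s(\Omega)}\lesssim|\tau|^{-1}.
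\]
\end{lem}

\begin{proof}
The second form follows from the first by replacing $\tau$ with $-\tau$ and taking complex conjugates.

1. Use coordinates $z=te^{i\vartheta}$ with $t>0$, $0<\vartheta<2\pi$, and identify $L^2(\R^d)$ with $L^2(t\,dt\,dy''\,d\vartheta)$. The operator $-t(\partial_t^2+t^{-1}\partial_t+\Delta_{y''})t$ is symmetric and non-negative on test functions in $L^2(t\,dt\,dy'')$. Let $A$ be its Friedrichs extension. As differential operators,
\[
z^{-i\tau}\,t\Delta t\,z^{i\tau}=t^{-i\tau}\big((\partial_\vartheta-\tau)^2-A\big)t^{i\tau}.
\]
Expand in the orthogonal basis $e^{in\vartheta}$, $n\in\mathbb Z+\frac12$, and define
\[
G_\tau=t^{-i\tau}\Big(\bigoplus_n\big((in-\tau)^2-A\big)^{-1}\Big)t^{i\tau}.
\]
Since $A$ is self-adjoint and $|\mathrm{Im}\,(in-\tau)^2|=2|n\tau|\ge|\tau|$, the norm of $G_\tau$ on $L^2$ is at most $|\tau|^{-1}$. For compactly supported $f$, the function $R_\tau f:=tG_\tau(tf)$ satisfies $\Delta(z^{i\tau}R_\tau f)=z^{i\tau}f$ on $\R^d_+$ in the sense of distributions.

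2. The operator $G_\tau$ commutes with three kinds of unitary groups: translations in $y''$, dilations of $(t,y'')$, and multiplication of the $n$-th mode by $e^{ina}$, $a\in\R$. For the dilations, note that they commute with $A$ and change $t^{\pm i\tau}$ by reciprocal constants. On $\R^d_+$ the generators of these groups act as
\[
\partial_{y_2},\dots,\partial_{y_{d-1}},\qquad t\partial_t+y''\cdot\nabla_{y''}+d/2,\qquad\partial_\vartheta.
\]
These vector fields span the tangent space at every point. If $f\in H^s$ is supported in $\bar\Omega$ and $X$ is a product of at most $s$ generators, then $XG_\tau f=G_\tau Xf$. Therefore
\[
\|R_\tau f\|_{H^s(\Omega)}\lesssim|\tau|^{-1}\|f\|_{H^s}.
\]

3. As $H^s$ is an algebra, for large $|\tau|$ a Neumann series solves $f=q+qR_\tau f$, with $f$ supported in $\bar\Omega$ and bounded in $H^s$. Since $z^{i\tau}$ is harmonic, $r=R_\tau f$ has the required properties.
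\end{proof}

\subsection{A microlocal estimate}

The next lemma is a standard $T^*T$ computation, cf.\ \cite{Ho73}.

\begin{lem}\label{lem-osc}
Let $\psi(x,\theta)$ be real and smooth for $x\in B$ and $\theta$ near $\theta_0\in\R^d$. Suppose that $x\mapsto\nabla_\theta\psi(x,\theta_0)$ is a diffeomorphism of $B$ onto its image. Let $B'$ be a ball with $\overline{B'}\subset B$, and let $\Theta$ be a sufficiently small ball about $\theta_0$. For real $a\in C_c^\infty(B'\times\Theta)$ put
\[
T_af(\theta)=\Big(\frac\rho{2\pi}\Big)^{d/2}\int e^{-i\rho\psi(x,\theta)}a(x,\theta)f(x)\,dx .
\]
Then $T_a^*T_a=\Op_\rho(b)+O(\rho^{-1})$ in operator norm on $L^2$. Here $0\le b\in C_c^\infty(\R^{2d})$, and $b(x,\nabla_x\psi(x,\theta))>0$ whenever $a(x,\theta)\ne0$. In particular $T_a$ is bounded uniformly in $\rho\ge1$.
\end{lem}

\begin{proof}
The kernel of $T_a^*T_a$ is
\[
\Big(\frac\rho{2\pi}\Big)^d\int e^{i\rho(\psi(x,\theta)-\psi(x',\theta))}a(x,\theta)a(x',\theta)\,d\theta.
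\]
If $\Theta$ is small, then $|\nabla_\theta\psi(x,\theta)-\nabla_\theta\psi(x',\theta)|\gtrsim|x-x'|$ for $x,x'\in B'$ and $\theta\in\Theta$. By integration by parts, the kernel is $O(\rho^{-N})$ outside any fixed neighbourhood of the diagonal. Near the diagonal write
\[
\psi(x,\theta)-\psi(x',\theta)=(x-x')\cdot\xi,\qquad\xi=\int_0^1\nabla_x\psi(x'+u(x-x'),\theta)\,du.
\]
The Jacobian $\partial\xi/\partial\theta$ is uniformly close to the invertible matrix $\nabla_\theta\nabla_x\psi(x,\theta_0)$, so $\theta\mapsto\xi$ is a diffeomorphism on $\Theta$. After a smooth cut-off in $x-x'$ the kernel becomes $(\rho/2\pi)^d\int e^{i\rho(x-x')\cdot\xi}\tilde b(x,x',\xi)d\xi$ with $\tilde b\in C_c^\infty$. Put $b(x,\xi)=\tilde b(x,x,\xi)$. This equals $a^2/|\det\nabla_\theta\nabla_x\psi|$ at $\xi=\nabla_x\psi(x,\theta)$ and vanishes elsewhere. Replacing $\tilde b$ by $b$ changes the kernel by $O(|x-x'|\rho^d(1+\rho|x-x'|)^{-d-2})$. Schur's test completes the proof.
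\end{proof}

\begin{prop}\label{prop-mic}
Let $\beta>0$, and let $p$ be smooth with compact support in
\[
\{(x,\xi):\ x\in B,\ 0<\tfrac\pi4\ell_B(x)|\xi|<\beta\}.
\]
Then for all large $\rho$,
\[
\|\Op_\rho(p)h\|_{L^2}\lesssim e^{\beta\rho}\delta+\rho^{-1/2}\|h\|_{L^2}.
\]
\end{prop}

\begin{proof}
1. Fix $(x_0,\xi_0)\in\supp p$ and put $\sigma_0=\ell_B(x_0)|\xi_0|/4$, so that $0<\pi\sigma_0<\beta$. Let $\Phi:B\to\R^d_+$ be a M\"obius map with $\Phi(x_0)=e_d$ that sends the direction of $\xi_0$ to that of $e_d$. As $\Phi$ is a hyperbolic isometry,
\begin{equation}\label{grad}
\nabla\Phi_d(x_0)=\frac2{\ell_B(x_0)}\frac{\xi_0}{|\xi_0|}.
\end{equation}
For $u\in\R$ and $c=(0,c'',0)$, the map
\[
M_{u,c}(y)=\frac{y-|y|^2c}{1-2c\cdot y+|c|^2|y|^2}+ue_1
\]
is a M\"obius automorphism of $\R^d_+$. Indeed, it is composed of two inversions in the unit sphere and two horizontal translations. For $\theta=(\sigma,u,c'')\in\R^d$ near $\theta_0=(\sigma_0,0,0)$ define
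\[
\Phi_\theta=M_{u,c}\circ\Phi,\qquad\psi(x,\theta)=\sigma\log|z(\Phi_\theta(x))|^2 .
\]
By (\ref{grad}), $\nabla_x\psi(x_0,\theta_0)=2\sigma_0\nabla\Phi_d(x_0)=\xi_0$. With $y=\Phi(x)$, differentiation in $\theta$ gives
\[
\nabla_\theta\psi(x,\theta_0)=\big(\log|z|^2,\ 2\sigma_0y_1/|z|^2,\ 4\sigma_0y''\big).
\]
This vector determines $|z|$, $y_1$, $y''$ and then $y_d=(|z|^2-y_1^2)^{1/2}>0$, all smoothly. So Lemma \ref{lem-osc} applies. We choose $B'\supset\bar\OO\cup\{x_0\}$, and we take $\Theta$ so small that $\sigma_0/2\le\sigma\le\sigma_1$ on $\Theta$, for some $\sigma_1<\beta/\pi$.

2. For $\theta\in\Theta$, transplant $q_1,q_2$ to $\R^d_+$ by $\Phi_\theta^{-1}$, as in (\ref{kelvin}). The resulting potentials are bounded in $H^s$, and the sets $\Phi_\theta(B')$ lie in a fixed ball $\Omega$ with $\bar\Omega\subset\R^d_+$. Apply Lemma \ref{lem-cgo} with $\tau=-\rho\sigma$, using the first form for $q_1$ and the second for $q_2$. Transplanting back gives solutions $u_1,u_2$ on $B$. Since $0<\arg z<\pi$, we have $|z^{i\tau}|\le e^{\pi\rho\sigma}$ and $|\bar z^{\,i\tau}|\le1$. Hence
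\begin{equation}\label{cost}
\|u_1\|_{H^s(\OO)}\|u_2\|_{H^s(\OO)}\lesssim\rho^{2s}e^{\pi\sigma_1\rho}.
\end{equation}
Also $z^{i\tau}\bar z^{\,i\tau}=|z|^{2i\tau}$, so that
\[
u_1u_2=e^{-i\rho\psi(\cdot,\theta)}\big(|\Phi_\theta'|^{d-2}+r_\theta\big),\qquad\|r_\theta\|_{H^s(B')}\lesssim\rho^{-1}.
\]

3. Let $\chi_1\in C_c^\infty(B')$ equal $1$ on $\bar\OO\cup\{x_0\}$, and let $\chi_2\in C_c^\infty(\Theta)$ satisfy $\chi_2(\theta_0)=1$. Put $a_0=\chi_1(x)\chi_2(\theta)$ and $a=a_0|\Phi_\theta'|^{d-2}$. On a cube containing $B$, expand $\chi_1r_\theta=\sum_{k\in\mathbb Z^d}c_k(\theta)\mathrm e_k$ in Fourier exponentials of modulus one. Then $\sum_k\langle k\rangle^{2s}|c_k(\theta)|^2\lesssim\rho^{-2}$. By (\ref{aless2}), (\ref{cost}) and the Cauchy--Schwarz inequality, for each $\theta\in\Theta$,
\[
|T_ah(\theta)|^2\lesssim e^{2\beta\rho}\delta^2+\Big|\sum_kc_k(\theta)T_{a_0}(\mathrm e_kh)(\theta)\Big|^2\lesssim e^{2\beta\rho}\delta^2+\rho^{-2}\sum_k\langle k\rangle^{-2s}|T_{a_0}(\mathrm e_kh)(\theta)|^2.
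\]
We integrate over $\Theta$, using $2s>d$ and Lemma \ref{lem-osc}. This gives a symbol $b\ge0$ with $b(x_0,\xi_0)>0$ such that
\begin{equation}\label{quad}
\mathrm{Re}\,\langle\Op_\rho(b)h,h\rangle_{L^2}\lesssim e^{2\beta\rho}\delta^2+\rho^{-1}\|h\|_{L^2}^2 .
\end{equation}

4. By compactness, some finite positive combination $b$ of such symbols satisfies $b\ge|p|^2$. It still obeys (\ref{quad}). We now use two facts from \cite[Chapter 4]{Z12}. First, $\Op_\rho(p)^*\Op_\rho(p)=\Op_\rho(|p|^2)+O(\rho^{-1})$. Second, the sharp G\aa rding inequality for the non-negative symbol $b-|p|^2$ states that $\mathrm{Re}\,\Op_\rho(b-|p|^2)\ge-C\rho^{-1}$. Together with (\ref{quad}) they prove the proposition.
\end{proof}

\section{Almost transparent radial potentials}\label{sec-tr}

For a function $g$ on $\R^d$ write $g^{(\rho)}=\rho^{d/2-s}g(\rho\,\cdot)$. Then $\|g^{(\rho)}\|_{H^s}\lesssim\|g\|_{H^s}$ for $\rho\ge1$.

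\begin{prop}\label{prop-tr}
Let $g$ be a real radial Schwartz function with $\hat g=0$ on $\BB$. For all large $\rho$ there is a real radial $q\in H^s(\R^d)$, supported in $\bar\BB$, such that $\|q-g^{(\rho)}\|_{H^s}\to0$ as $\rho\to\infty$, and
\[
\Big|\int_\BB quu^0\Big|\lesssim e^{-\pi\rho/4}\|u\|_{H^1(\BB)}\|u^0\|_{H^1(\BB)}\qquad\text{whenever }\Delta u=qu,\ \Delta u^0=0\text{ on }\BB.
\]
\end{prop}

The proof needs three lemmas.

\begin{lem}\label{lem-scale}
Let $\Psi$ be a diffeomorphism near $x_0$ with $\Psi(x_0)=0$, let $w$ be smooth near $x_0$, and let $g\in C_c^\infty(\R^d)$. Then, as $\rho\to\infty$,
\[
w\cdot(g^{(\rho)}\circ\Psi)-w(x_0)\,g^{(\rho)}\big(\Psi'(x_0)(\cdot-x_0)\big)\to0\quad\text{in }H^s.
\]
\end{lem}

\begin{proof}
The functions $x\mapsto w(x_0+x/\rho)\,g(\rho\Psi(x_0+x/\rho))$ are supported in a fixed compact set. They converge with all derivatives to $w(x_0)g(\Psi'(x_0)x)$. Rescaling gives the claim.
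\end{proof}

We parametrise $\BB$ by the diffeomorphism
\[
X:\R^d\to\BB,\qquad X(y)=\tanh(|y|)\,y/|y|,
\]
for which $X'(0)$ is the identity. A function $q$ on $\BB$ corresponds to the density $p=(q\circ X)\det X'$ on $\R^d$. The monomial $|x|^{2l}$ becomes $T_l(y)=\tanh^{2l}|y|$, for $l=0,1,2,\dots$

The derivatives of $X^{-1}$ and of $1/\det X'$ grow at most like powers of $(1-|x|)^{-1}\asymp e^{2|y|}$. We can therefore fix $a>0$ so large that
\begin{equation}\label{weights}
\|q\|_\infty\lesssim\|e^{a|y|}p\|_\infty,\qquad\|q\|_{H^s(\R^d)}\lesssim\sum_{j\le s}\|e^{a|y|}\nabla^jp\|_{L^2}.
\end{equation}
Here $q$ is extended by zero; the second inequality holds for $p\in C_c^\infty$ and extends by density. Let $\mathcal M$ be the Banach space of rotation invariant signed measures on $\R^d$ with finite norm $\|\mu\|_{\mathcal M}=\int e^{a|y|}d|\mu|$.

Let $q$ be radial with $\|q\|_\infty\le1$. The difference of the Dirichlet-to-Neumann maps of $\Delta-q$ and $\Delta$ on $\BB$ acts on spherical harmonics of degree $l$ as multiplication by a number $m_l(q)$.

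\begin{lem}\label{lem-born}
Let $q$ be real and radial with $\|q\|_\infty\le1$ and $p\in\mathcal M$. There is $N(q)\in\mathcal M$ such that
\[
|S^{d-1}|\,m_l(q)=\int T_l\,p\,dy+\int T_l\,dN(q)\qquad\text{for all }l\ge0.
\]
For two such potentials,
\[
\|N(q)\|_{\mathcal M}\lesssim\|q\|_\infty\|p\|_{\mathcal M},\qquad\|N(q)-N(q')\|_{\mathcal M}\lesssim\|q\|_\infty\|p-p'\|_{\mathcal M}+\|q-q'\|_\infty\|p'\|_{\mathcal M}.
\]
\end{lem}

\begin{proof}
In degree $l$, the Dirichlet Green function of $-\Delta$ with respect to $r^{d-1}dr$ is
\[
G_l(r,r')=\int_{\max(r,r')}^1\Big(\frac{rr'}{\sigma^2}\Big)^l\sigma^{1-d}d\sigma .
\]
It satisfies $0\le G_l\le G_0$ and $\int_0^1G_0(r,r')r'^{\,d-1}dr'=(1-r^2)/(2d)$. The radial factor $u_l$ of the solution, normalised by $u_l(1)=1$, obeys $u_l=r^l-G_l(qu_l)$. By Green's formula, $m_l(q)=\int_0^1qu_l\,r^{l+d-1}dr$. Inserting the Neumann series for $u_l$ gives
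\[
m_l(q)=\sum_{n\ge1}(-1)^{n-1}\int\varrho^{2l}\prod_{i=1}^nq(r_i)r_i^{d-1}dr_i\prod_{i=1}^{n-1}\sigma_i^{1-d}d\sigma_i,\qquad\varrho=\frac{r_1\cdots r_n}{\sigma_1\cdots\sigma_{n-1}}.
\]
The integral is over $0<r_i<1$ and $\max(r_i,r_{i+1})<\sigma_i<1$. It depends on $l$ only through $\varrho^{2l}$.

The term $n=1$ equals $|S^{d-1}|^{-1}\int T_lp\,dy$. Let $N(q)$ be $|S^{d-1}|$ times the sum over $n\ge2$ of the signed measures above, pushed forward by $|y|=\operatorname{artanh}\varrho$ and spread uniformly over spheres. Since $\varrho\le r_1$, the weight $e^{a|y|}$ is at most its value at $r_1$. Integrating out the pairs $(\sigma_{n-1},r_n),\dots,(\sigma_1,r_2)$ in turn bounds the norm of the $n$-th term by $(\|q\|_\infty/2d)^{n-1}\|p\|_{\mathcal M}$. Summation gives the first estimate. The second follows in the same way after telescoping the product $\prod_i q(r_i)$.
\end{proof}

\begin{lem}\label{lem-strip}
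For all $l\ge0$ and $y_0\in\R^d$, the function $Q(y)=T_l(y_0+y)e^{-|y|^2}$ satisfies $|\hat Q(\xi)|\le C_de^{-\pi|\xi|/4}$.
\end{lem}

\begin{proof}
For $y\in\mathbb C^d$,
\[
2\big(\mathrm{Im}\sqrt{y\cdot y}\big)^2=|y\cdot y|-\mathrm{Re}(y\cdot y)\le2|\mathrm{Im}\,y|^2.
\]
The function $\tanh^2$ is even, and holomorphic on the strip $|\mathrm{Im}\,\zeta|<\pi/2$. So $T_l(y)=\tanh^{2l}\sqrt{y\cdot y}$ is holomorphic for $|\mathrm{Im}\,y|<\pi/2$. The identity
\[
|\tanh(u+iv)|^2=\frac{\cosh2u-\cos2v}{\cosh2u+\cos2v}
\]
shows that $|T_l|\le1$ for $|\mathrm{Im}\,y|\le\pi/4$. It remains to shift the contour in the Fourier integral by $-i\frac\pi4\xi/|\xi|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-tr}]
1. Let $k$ be a real radial Schwartz function with $\hat k=1$ on $\BB$. Define
\[
k_\rho(y)=\rho^dk(\rho y)e^{-|y|^2},\qquad p_0(y)=g^{(\rho)}(y)e^{-|y|^2}.
\]
In the notation of Lemma \ref{lem-strip},
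\[
(T_l-k_\rho*T_l)(y_0)=(2\pi)^{-d}\int\hat Q(\xi)\big(1-\hat k(\xi/\rho)\big)d\xi,
\]
and, with $y_0=0$,
\[
\int T_lp_0\,dy=(2\pi)^{-d}\rho^{-d/2-s}\int\hat Q(\xi)\hat g(\xi/\rho)\,d\xi .
\]
Both integrands vanish for $|\xi|\le\rho$. So, uniformly in $l$,
\begin{equation}\label{small}
\|T_l-k_\rho*T_l\|_\infty\lesssim\rho^{d-1}e^{-\pi\rho/4},\qquad\Big|\int T_lp_0\,dy\Big|\lesssim e^{-\pi\rho/4}.
\end{equation}
Since $e^{a|y+y'|}\le e^{a|y|}e^{a|y'|}$, Young's inequality also gives
\begin{equation}\label{young}
\|e^{a|y|}\nabla^j(k_\rho*\mu)\|_{L^m}\lesssim\rho^{j+d-d/m}\|\mu\|_{\mathcal M},\qquad0\le j\le s,\quad m\in\{1,2,\infty\}.
\end{equation}

2. For $\mu$ in the closed ball $\{\|\mu\|_{\mathcal M}\le\rho^{-d/2-s}\}$, let $q_\mu$ be the potential that corresponds to
\[
p_\mu=p_0-k_\rho*\mu.
\]
By (\ref{weights}) and (\ref{young}),
\[
\|q_\mu\|_\infty\lesssim\rho^{d/2-s},\qquad\|p_\mu\|_{\mathcal M}\lesssim\rho^{-d/2-s},\qquad\rho^{-d}\|q_\mu-q_{\mu'}\|_\infty+\|p_\mu-p_{\mu'}\|_{\mathcal M}\lesssim\|\mu-\mu'\|_{\mathcal M}.
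\]
Lemma \ref{lem-born} now shows that $\|N(q_\mu)\|_{\mathcal M}\lesssim\rho^{-2s}$, and that $\mu\mapsto N(q_\mu)$ has Lipschitz constant $O(\rho^{d/2-s})$. As $s>d/2$, for large $\rho$ this map is a contraction of the ball. Let $\mu$ be its fixed point and put $q=q_\mu$. Then $\|\mu\|_{\mathcal M}\lesssim\rho^{-2s}$.

3. By Lemma \ref{lem-born} and the identity $N(q)=\mu$,
\[
|S^{d-1}|\,m_l(q)=\int T_lp_0\,dy+\int(T_l-k_\rho*T_l)\,d\mu .
\]
So (\ref{small}) gives $\sup_l|m_l(q)|\lesssim e^{-\pi\rho/4}$. By Green's formula,
\[
\Big|\int_\BB quu^0\Big|\le\sup_l|m_l(q)|\,\|u\|_{L^2(\partial\BB)}\|u^0\|_{L^2(\partial\BB)},
\]
and the trace theorem gives the stated inequality.

4. Let $q_0$ correspond to $p_0$. By (\ref{weights}) and (\ref{young}),
\[
\|q-q_0\|_{H^s}\lesssim\rho^{s+d/2}\rho^{-2s}\to0.
\]
By (\ref{weights}), the linear map $g\mapsto q_0-g^{(\rho)}$ is bounded on $H^s$ uniformly in $\rho$. On $C_c^\infty$ it tends to zero, by Lemma \ref{lem-scale} with $\Psi=X^{-1}$. It therefore tends to zero for every $g\in H^s$, and $\|q-g^{(\rho)}\|_{H^s}\to0$.
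\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AN19} K.~Abraham and R.~Nickl, On statistical Calder\'on problems, \emph{Math. Stat. Learn.} 2 (2019).
\bibitem{AS19} G.~S.~Alberti and M.~Santacesaria, Calder\'on's inverse problem with a finite number of measurements, \emph{Forum Math. Sigma} 7 (2019).
\bibitem{A88} G.~Alessandrini, Stable determination of conductivity by boundary measurements, \emph{Appl. Anal.} 27 (1988).
\bibitem{AS17} G.~Alessandrini and A.~Scapin, Depth dependent resolution in electrical impedance tomography, \emph{J. Inverse Ill-Posed Probl.} 25 (2017).
\bibitem{BC96} C.~A.~Berenstein and E.~Casadio Tarabusi, Integral geometry in hyperbolic spaces and electrical impedance tomography, \emph{SIAM J. Appl. Math.} 56 (1996).
\bibitem{C80} A.~P.~Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Soc. Brasil. Mat., 1980.
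\bibitem{CY00} J.~Cheng and M.~Yamamoto, One new strategy for a priori choice of regularizing parameters in Tikhonov's regularization, \emph{Inverse Problems} 16 (2000).
\bibitem{DMMN} T.~Daud\'e, F.~Maci\`a, C.~Mero\~no and F.~Nicoleau, Stable factorization of the Calder\'on problem via the Born approximation, preprint, 2024.
\bibitem{D92} D.~C.~Dobson, Estimates on resolution and stabilization for the linearized inverse conductivity problem, \emph{Inverse Problems} 8 (1992).
\bibitem{DKSU09} D.~Dos Santos Ferreira, C.~E.~Kenig, M.~Salo and G.~Uhlmann, Limiting Carleman weights and anisotropic inverse problems, \emph{Invent. Math.} 178 (2009).
\bibitem{GH20} H.~Garde and N.~Hyv\"onen, Optimal depth-dependent distinguishability bounds for electrical impedance tomography in arbitrary dimension, \emph{SIAM J. Appl. Math.} 80 (2020).
\bibitem{GK99} G.~K.~Golubev and R.~Z.~Khasminskii, A statistical approach to some inverse problems for partial differential equations, \emph{Probl. Inf. Transm.} 35 (1999).
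\bibitem{H96} P.~H\"ahner, A periodic Faddeev-type solution operator, \emph{J. Differential Equations} 128 (1996).
\bibitem{HH01} P.~H\"ahner and T.~Hohage, New stability estimates for the inverse acoustic inhomogeneous medium problem and applications, \emph{SIAM J. Math. Anal.} 33 (2001).
\bibitem{Ho73} L.~H\"ormander, Oscillatory integrals and multipliers on $FL^p$, \emph{Ark. Mat.} 11 (1973).
\bibitem{IN14} M.~I.~Isaev and R.~G.~Novikov, Effectivized H\"older-logarithmic stability estimates for the Gel'fand inverse problem, \emph{Inverse Problems} 30 (2014).
\bibitem{KSaU11} C.~E.~Kenig, M.~Salo and G.~Uhlmann, Inverse problems for the anisotropic Maxwell equations, \emph{Duke Math. J.} 157 (2011).
\bibitem{KSU07} C.~E.~Kenig, J.~Sj\"ostrand and G.~Uhlmann, The Calder\'on problem with partial data, \emph{Ann. of Math.} 165 (2007).
\bibitem{KRS21} H.~Koch, A.~R\"uland and M.~Salo, On instability mechanisms for inverse problems, \emph{Ars Inveniendi Analytica} (2021).
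\bibitem{M01} N.~Mandache, Exponential instability in an inverse problem for the Schr\"odinger equation, \emph{Inverse Problems} 17 (2001).
\bibitem{NUW09} S.~Nagayasu, G.~Uhlmann and J.-N.~Wang, A depth-dependent stability estimate in electrical impedance tomography, \emph{Inverse Problems} 25 (2009).
\bibitem{NGW20} R.~Nickl, S.~van de Geer and S.~Wang, Convergence rates for penalized least squares estimators in PDE constrained regression problems, \emph{SIAM/ASA J. Uncertain. Quantif.} 8 (2020).
\bibitem{N11} R.~G.~Novikov, New global stability estimates for the Gel'fand--Calder\'on inverse problem, \emph{Inverse Problems} 27 (2011).
\bibitem{P02} V.~P.~Palamodov, Gabor analysis of the continuum model for impedance tomography, \emph{Ark. Mat.} 40 (2002).
\bibitem{P80} M.~S.~Pinsker, Optimal filtering of square-integrable signals in Gaussian noise, \emph{Probl. Inf. Transm.} 16 (1980).
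\bibitem{SJ26} L.~Sarieddine and R.~Jimenez, Singular value counts and metric entropy in Calder\'on's inverse conductivity problem, arXiv:2611.37652 (2026).
\bibitem{Lin26} Sharp exhaustive Lipschitz stability for a linearized Calder\'on problem, arXiv:2612.07951 (2026).
\bibitem{S99} B.~Simon, A new approach to inverse spectral theory, I. Fundamental formalism, \emph{Ann. of Math.} 150 (1999).
\bibitem{SU87} J.~Sylvester and G.~Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987).
\bibitem{vdG01} S.~van de Geer, Least squares estimation with complexity penalties, \emph{Math. Methods Statist.} 10 (2001).
\bibitem{Z12} M.~Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
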